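\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Continuous densities for Bernoulli convolutions with parameter close to one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper gives an arithmetic criterion for the Fourier transform of a Bernoulli convolution $\nu_\lambda$ to belong to $L^p$. The proof combines a linear recursion with prescribed spectrum, Hankel determinants, and a multiscale count of the frequencies at which the Fourier transform is large. We deduce that Lehmer's conjecture implies that $\nu_\lambda$ has a continuous density for every $\lambda$ close enough to $1$. Without any conjecture, we obtain a continuous density for the rational parameters $a/b$ with $1-a/b\leq c/\log\log(3b)$, and for some convolution power of $\nu_\lambda$ whenever $1/\lambda$ is algebraic and is neither a Pisot nor a Salem number. The first two results extend to self-affine measures on $\R^s$. For similarities, the condition on the determinant depends only logarithmically on $s$.
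\end{abstract}

\maketitle

{\small\noindent
{\bf AMS Classification.} 28A80, 42A38, 11R06, 11J71, 60G30

\bigskip\noindent{\bf Keywords.} Bernoulli convolutions, absolute continuity, Mahler measure, Lehmer's conjecture, linear recursions, Hankel determinants.}

\section{Introduction}

This paper aims at proving that Bernoulli convolutions have a continuous density when their parameter is close to $1$. For $\lambda\in(0,1)$, the Bernoulli convolution $\nu_\lambda$ is the law of $\sum_{n\geq0}\pm\lambda^n$, with independent fair signs. Erd\H{o}s proved that $\nu_\lambda$ is singular when $1/\lambda$ is a Pisot number in $(1,2)$ \cite{E39}, and absolutely continuous for almost every $\lambda$ close to $1$ \cite{E40}. This left open whether $\nu_\lambda$ is absolutely continuous for {\it every} $\lambda$ close to $1$ (see \cite{PSS} for a survey).

We show that the answer is positive if Lehmer's conjecture holds. Recall that the Mahler measure of $P=p_d\prod_j(X-z_j)$ is $M(P)=|p_d|\prod_j\max(1,|z_j|)$, and that the Mahler measure of an algebraic number is that of its minimal polynomial over $\Z$. The conjecture, which originates in \cite{Lehmer}, states that for some $\mu>0$,
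\begin{equation}\label{eq:Lehmer}
\text{no polynomial } P\in\Z[X] \text{ satisfies } 0<\log M(P)<\mu.
\end{equation}
We also show, with no conjecture, that there are rational parameters in $(1/2,1)$ for which the density exists and is bounded. More precisely, there is an absolute constant $c>0$ such that $\nu_{a/b}$ has a continuous density as soon as
\begin{equation}\label{eq:rational}
0<1-\frac ab\leq\frac{c}{\log\log(3b)}.
\end{equation}

Much is known for typical parameters. Solomyak \cite{Sol} proved absolute continuity for almost every $\lambda\in(1/2,1)$. Building on the work of Hochman \cite{Hoch}, Shmerkin \cite{Sh14,Sh19} proved that the exceptions have Hausdorff dimension zero, and that the same holds in $(1/\sqrt2,1)$ for the continuity of the density. Our results are {\it not} of this kind, since they leave no unspecified exceptional set.

They are {\it not} statements about dimension either. Lehmer's conjecture is known to imply that $\dim\nu_\lambda=1$ for all $\lambda$ close to $1$. This is due to Breuillard and Varj\'u \cite{BV} for algebraic parameters, while Varj\'u \cite{Vtr} proved full dimension for all transcendental $\lambda>1/2$ unconditionally. A measure of full dimension may still be singular.

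The closest earlier works concern explicit algebraic parameters. Garsia \cite{Garsia} obtained bounded densities for the inverses of certain algebraic integers of Mahler measure $2$. Varj\'u \cite{Vac} obtained a density in $L\log L$ when
\[
1-\lambda\leq c_\epsilon\min\big(\log M(\lambda),(\log M(\lambda))^{-1-\epsilon}\big).
\]
Following \cite{Kittle}, Kittle and Kogler \cite{KK} proved absolute continuity with $(\log\log M(\lambda))^{-2}$ as the second term of the minimum. These results do not give bounded densities, and they do not apply to transcendental parameters. For rational numbers, condition \eqref{eq:rational} is weaker than theirs when $b$ is large, and our conclusion is stronger. For general algebraic numbers our unconditional theorem involves the degree, so it does not contain theirs. To our knowledge, neither absolute continuity near $1$ under \eqref{eq:Lehmer} nor a bounded density for a rational parameter in $(1/2,1)$ was previously known.

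Our treatment of higher dimensions uses an idea from time integration. In their linearly implicit methods, Dujardin and Lacroix-Violet \cite{DLV} predict a quantity with an auxiliary variable that follows an explicit linear recursion. They observe that the consistency conditions leave exactly enough freedom to prescribe the spectrum of this recursion. We apply this idea to the sequences that appear in the Fourier transform of a self-affine measure, and we place the spectrum so that the amplification of errors does not depend on the dimension. The resulting recursion is used twice. It bounds Hankel determinants, following the method of Pisot \cite{Pisot} (see also \cite{Salem,Cantor}), and it encodes frequencies by their prediction errors, following Erd\H{o}s \cite{E40} and Kahane \cite{Kahane}. Estimates of the first type give a logarithmic decay of the Fourier transform, as obtained for algebraic parameters in \cite{Kershner,BS}. This is far from integrability, and the counting argument of Section \ref{subsec:count} is what closes the gap. The principle that a gain on each of a geometric sequence of time windows can suffice for absolute continuity appears, in a different form, in \cite{Vac,Kittle}.

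The paper is organized in the following way. In Section \ref{sec:crit}, we construct the recursion (Theorem \ref{th:spec}), we study the sequences that stay close to the integers (Theorem \ref{th:arith}) and we count them (Theorem \ref{th:count}). This yields an unconditional criterion, Corollary \ref{cor:crit}. In Section \ref{sec:appl}, we apply it to all parameters close to $1$ under \eqref{eq:Lehmer} (Theorem \ref{th:Lehmer}), to algebraic parameters (Theorem \ref{th:alg}) and to convolution powers (Theorem \ref{th:power}). We do not prove absolute continuity on a whole neighbourhood of $1$ without assuming \eqref{eq:Lehmer}.

\section{An arithmetic criterion for the integrability of the Fourier transform}
\label{sec:crit}

\subsection{Introduction of the recursion}

Let $A\in GL_s(\R)$ have spectral radius $\rho(A)<1$, and let $v\in\R^s$ be cyclic for $A$, which means that $v,Av,\dots,A^{s-1}v$ span $\R^s$. We denote by $\nu_{A,v}$ the law of $\sum_{n\geq0}\pm A^nv$, so that
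\[
\widehat\nu_{A,v}(\xi)=\prod_{n\geq0}\cos\langle\xi,A^nv\rangle .
\]
The measure $\nu_\lambda$ corresponds to $s=1$, $A=\lambda$ and $v=1$. Let $\theta_1,\dots,\theta_s$ be the eigenvalues of $A^{-1}$, and set $\Delta=|\theta_1\cdots\theta_s|=1/|\det A|$. We fix a real number $\Delta_0\geq\max(2,\Delta)$ and an integer $q$, and define $\delta$ and $u$, in such a way that
\begin{equation}\label{eq:param}
\delta=\frac1{8\Delta_0^2},\qquad q\geq\max\Big(s,\frac1\delta,\frac1{\log(1/\rho(A))}\Big),\qquad u=q^3 .
\end{equation}
In particular $q\geq32$ and $\Delta\delta\leq1/16$. Throughout Section \ref{sec:crit}, the constants $C,C_0,C_1$ depend on $\Delta_0$ only, and $C$ may change at each occurrence.

Let $W$ be the space of the sequences
\[
y_n=\langle\xi,A^{-n-1}v\rangle,\qquad n\in\Z,
\]
for $\xi\in\R^s$. Since $v$ is cyclic, $\xi\mapsto y$ is an isomorphism, which carries the Lebesgue measure to $W$. The shift $(\tau y)_n=y_{n+1}$ preserves $W$, where it is similar to the transpose of $A^{-1}$. For a real sequence $x$ that is square summable at $-\infty$, we set
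\[
N_n(x)=\Big(\sum_{j<n}x_j^2\Big)^{1/2}.
\]
Each $N_n$ is a Euclidean norm on $W$, and $N_n(y)=N_0(\tau^ny)$.

For $r\in\R$, we write $[r]=\lfloor r+1/2\rfloor$ and $\|r\|=|r-[r]|$. Intervals of indices are intervals of $\Z$. For such an interval $I$, we set $S_I(y)=\sum_{n\in I}\|y_n\|^2$, and we write $S=S_{(-\infty,0)}$. Since $|\cos\pi r|\leq e^{-\|r\|^2}$, we have
\begin{equation}\label{eq:Fourier}
|\widehat\nu_{A,v}(\pi\xi)|\leq e^{-S(y)} .
\end{equation}
Hence we have to count the sequences of $W$ that are close to integer sequences. To this end, we predict each term of a sequence $x$ from the earlier ones, with an auxiliary variable $\gamma$ and the explicit step
\begin{equation}\label{eq:step}
\gamma_n=\sum_{i=1}^s\alpha_i\gamma_{n-i}+\sum_{i=1}^s\beta_ix_{n-i},
\end{equation}
whose real coefficients are chosen below.

\subsection{Consistency and stability of the step \eqref{eq:step}}

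The next definition and the first assertion of Theorem \ref{th:spec} are adapted from \cite[Section 2.2]{DLV}, where polynomials play the role of $W$.

\begin{defi}
The step \eqref{eq:step} is consistent if it is satisfied by $\gamma=x=y$ for all $y\in W$. Its spectrum is the family of the roots of $X^s-\sum_i\alpha_iX^{s-i}$. It is strongly stable if its spectrum lies in the open unit disc.
\end{defi}

If the step is strongly stable and $x$ is square summable at $-\infty$, then \eqref{eq:step} has a unique solution $\gamma$ that is square summable at $-\infty$. We denote by $\F x=x-\gamma$ the prediction error.

\begin{theorem}\label{th:spec}
Every family $\zeta_1,\dots,\zeta_s$ of complex numbers that is invariant under conjugation is the spectrum of a unique consistent step \eqref{eq:step}. For $\zeta_j=1/\overline{\theta_j}$, this step is strongly stable, and $(\F x)_n=\sum_{i\geq0}f_ix_{n-i}$ with real, exponentially decaying coefficients. Moreover,
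\begin{equation}\label{eq:F}
f_0=1,\qquad \sum_{i\geq0}f_i^2=\Delta^2,\qquad N_n(\F x)\leq\Delta N_n(x),\qquad \F y=0\quad(y\in W).
\end{equation}
\end{theorem}

\begin{proof}
The spectrum determines the $\alpha_i$ through $1-\sum\alpha_iz^i=\prod(1-\zeta_jz)$. Consistency means that $1-\sum(\alpha_i+\beta_i)\tau^{-i}$ vanishes on $W$. The minimal polynomial of $A$ has degree $s$, so this is equivalent to $1-\sum(\alpha_i+\beta_i)z^i=\prod(1-\theta_jz)$, which determines the $\beta_i$. The step then reads $\prod(1-\zeta_j\tau^{-1})(x-\gamma)=\prod(1-\theta_j\tau^{-1})x$. For $\zeta_j=1/\overline{\theta_j}$, we obtain
\[
\sum_{i\geq0}f_iz^i=\prod_{j=1}^s\frac{1-\theta_jz}{1-z/\overline{\theta_j}}.
\]
This function has no pole in the closed unit disc, and its modulus is $\Delta$ on the unit circle. Parseval's identity gives the second assertion in \eqref{eq:F}. It gives the third one after replacing $x_j$ by $0$ for $j\geq n$. The last one is consistency.
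\end{proof}

From now on, $\F$ corresponds to this choice of the spectrum.

\begin{corollary}
For all $y\in W$ and $n\in\Z$,
\begin{equation}\label{eq:growth}
N_n(y)\leq N_{n+1}(y)\leq\Delta N_n(y),\qquad N_n(y)\leq\frac1{2u}N_{n+u}(y).
\end{equation}
Consequently,
\begin{equation}\label{eq:window}
N_b(y)\leq2\Big(\sum_{a\leq n<b}y_n^2\Big)^{1/2}\qquad\text{if } b-a\geq u .
\end{equation}
\end{corollary}

\begin{proof}
Since $y_n=-\sum_{i\geq1}f_iy_{n-i}$, we have $y_n^2\leq(\Delta^2-1)N_n(y)^2$. This gives the first bounds.

The operator $B=\tau^{-1}$ has norm at most $1$ on $(W,N_0)$, and spectral radius at most $e^{-1/q}$. The circle $|z|=e^{-1/(2q)}$ is at distance at least $1/(4q)$ from its spectrum. On this circle, the norm of $(z-B)^{-1}$ is at most $2^{s-1}/|\det(z-B)|\leq(8q)^q$. By Cauchy's formula and $q\geq32$, the norm of $B^u$ is at most $(8q)^qe^{-q^2/2}\leq e^{-q^2/4}\leq1/(2u)$. This proves \eqref{eq:growth}. Finally, \eqref{eq:window} follows from $N_a(y)\leq N_b(y)/2$.
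\end{proof}

\begin{remark}
The choice $\zeta_j=0$ gives the usual recurrence of order $s$, which can amplify errors by a factor $2^s$. One would then have to take $\delta$ exponentially small in $s$. Reflecting the eigenvalues across the unit circle, as is classical in linear filtering, reduces this factor to $\Delta$. For $s=1$, this only affects the constants.
\end{remark}

\subsection{Sequences that stay close to the integers}

\begin{defi}\label{def:sep}
Let $R\geq1$ be an integer. The space $W$ is $R$-separating if, for all integers $t\geq u$ and all $y\in W$,
\[
N_0(y)\leq\Delta^t\quad\text{and}\quad S_{[0,Rt)}(y)\leq\delta^2\qquad\text{imply}\qquad N_0(y)\leq\delta .
\]
\end{defi}

This property persists when $R$ increases. Since $W$ is invariant under $\tau$, it can be used with any origin of time.

\begin{theorem}\label{th:arith}
There exists an integer $C_0$ with the following property. Let $Q\geq1$ be an integer, and assume that $W$ is not $R$-separating for $R=C_0q^5Q$. Then there exist an integer $n_0\geq1$ and a nonzero polynomial $P\in\Z[X]$ such that
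\begin{equation}\label{eq:bad}
\deg P\leq n_0,\qquad M(P)\leq\Delta e^{1/Q},\qquad\min_{1\leq j\leq s}|P(\theta_j)|\leq e^{-Qn_0}.
\end{equation}
\end{theorem}

We first collect the tools of the proof. We denote by $|P|_1$ and $|P|_2$ the $\ell^1$ and $\ell^2$ norms of the coefficients of a polynomial, and we recall that $M(P)\leq|P|_2$ and $|P|_1\leq2^{\deg P}M(P)$. A lattice $\mathcal L\subset\Z^\ell$ is primitive if it contains all the integer points of its real span. In this case, $\mathcal L$ and $\mathcal L^\perp\cap\Z^\ell$ have the same covolume \cite{Schmidt}.

For a real matrix $Z$ with $m$ rows and at least $m$ columns, we denote by $\sigma_1(Z)\geq\sigma_2(Z)\geq\cdots$ its singular values, completed by zeros, and by $|Z|_{\rm HS}$ its Hilbert--Schmidt norm. The volume spanned by its rows is $\vol(Z)=\prod_{i\leq m}\sigma_i(Z)$.

\begin{lemma}\label{lem:vol}
If $Z=Z_1+Z_2$, where $Z_1$ has rank at most $s$ and $|Z_2|_{\rm HS}\leq\sqrt m/4$, then
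\[
\vol(Z)\leq2^{-m}(4m)^s\prod_{i=1}^s\big(1+\sigma_i(Z_1)\big).
\]
\end{lemma}

\begin{proof}
Weyl's inequalities give $\sigma_i(Z)\leq m(1+\sigma_i(Z_1))$ and $\sigma_{s+i}(Z)\leq\sigma_i(Z_2)$. The first bound suffices if $m\leq s$. If $m>s$, consider $\sigma_1(Z_2),\dots,\sigma_{m-s}(Z_2)$ together with $s$ copies of $1/4$. The mean of the squares of these $m$ numbers is at most $1/8$, so their product is at most $2^{-m}$. Thus $\prod_{i\leq m-s}\sigma_i(Z_2)\leq4^s2^{-m}$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:arith}]
By assumption, there exist $t\geq u$ and $y\in W$ with
\[
\delta<N_0(y)\leq\Delta^t,\qquad S_{[0,Rt)}(y)\leq\delta^2 .
\]
We write $y=K+\varepsilon$ with $K_n=[y_n]$, and we set $\ell=\lceil Rt/2\rceil$. Note that $s\leq t$ and $2\ell-2<Rt$. The proof has three parts. We find a short recurrence for $K$, we bound its Mahler measure, and we evaluate it at the $\theta_j$.

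\vskip0.2cm
\noindent{\bf First part.} For $1\leq m\leq\ell$, let $H_m(x)=(x_{i+j})_{0\leq i,j<m}$, and let $T$ be the lower triangular matrix of size $m$ with entries $f_{i-j}$. By \eqref{eq:F}, $T$ has determinant $1$ and norm at most $\Delta$. We write $TH_m(K)T^{\top}=Z_1+Z_2$, with
\[
Z_1=TH_m(y)T^{\top},\qquad Z_2=-TH_m(\varepsilon)T^{\top}.
\]
Then $|Z_2|_{\rm HS}\leq\Delta^2\delta\sqrt m\leq\sqrt m/4$. The rank of $Z_1$ is at most $s$, since the rows of $H_m(y)$ are restrictions of elements of $W$. Using $\F y=0$ once for each summation index, we obtain
\[
(Z_1)_{ij}=\sum_{a=0}^i\sum_{b=0}^jf_{i-a}f_{j-b}\,y_{a+b}=\sum_{a<0}\sum_{b<0}f_{i-a}f_{j-b}\,y_{a+b}.
\]
The Cauchy--Schwarz inequality for each value of $a+b$, followed by \eqref{eq:growth}, gives
\[
|(Z_1)_{ij}|\leq\Delta^2\sum_{n<0}|y_n|\leq\Delta^2\sqrt u\sum_{k\geq0}N_{-ku}(y)\leq2\sqrt u\,\Delta^{t+2}\leq e^{Ct}.
\]
Hence $\sigma_1(Z_1)\leq me^{Ct}$. Since $m\leq4s\,2^{m/(4s)}$, Lemma \ref{lem:vol} yields
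\[
|\det H_m(K)|\leq2^{-m}m^{2s}e^{Cst}\leq2^{-m/2}e^{Cst}.
\]
This determinant is an integer. It therefore vanishes for $n_0<m\leq\ell$, where $n_0=C_1st$ and $C_1$ is a suitable positive integer. We take $C_0\geq4C_1$, so that $n_0\leq\ell/2$ and $u\leq\ell$.

We now use Kronecker's argument. Let $d$ be the largest integer in $[0,\ell]$ with $\det H_d(K)\neq0$, where $\det H_0(K)=1$. Then $d\leq n_0$, and there is a monic rational polynomial $P_0$ of degree $d$ such that $L=P_0(\tau)K$ vanishes on $[0,d)$. Assume that $L$ vanishes on $[0,n)$ for some $n\in[d,\ell)$. By column operations in $H_{n+1}(K)$, we replace each column $j\geq d$ by $(L_{i+j-d})_{0\leq i\leq n}$. The upper right block of the new matrix is zero. Its lower right block, of size $n-d+1$, has $L_n$ on the antidiagonal and zeros above it. Thus
\[
0=\det H_{n+1}(K)=\pm\det H_d(K)\,L_n^{\,n-d+1},
\]
and $L_n=0$. Let $P$ be a scalar multiple of $P_0$ with coprime integer coefficients. By induction,
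\begin{equation}\label{eq:rec}
(P(\tau)K)_n=0\qquad\text{for }0\leq n<\ell .
\end{equation}

\vskip0.2cm
\noindent{\bf Second part.} If $d=0$, then $M(P)=1$. Assume $d\geq1$, and let $\mathcal L\subset\Z^\ell$ be generated by the coefficient vectors of $X^jP$ for $0\leq j<\ell-d$. This lattice is primitive by Gauss's lemma. The distance from $X^jP$ to the real span of $P,\dots,X^{j-1}P$ is $|UP|_2$ for some monic real polynomial $U$, and $|UP|_2\geq M(UP)\geq M(P)$. Hence the covolume of $\mathcal L$ is at least $M(P)^{\ell-d}$.

Let $Z=(K_{i+j})_{0\leq i<d,\,0\leq j<\ell}$. Its rows are independent because $\det H_d(K)\neq0$. By \eqref{eq:rec}, they belong to $\mathcal L^\perp\cap\Z^\ell$, which has rank $d$. Therefore
\begin{equation}\label{eq:lower}
M(P)^{\ell-d}\leq\vol(Z).
\end{equation}
We apply Lemma \ref{lem:vol} to $Z$, now with $Z_1=(y_{i+j})$ and $Z_2=-(\varepsilon_{i+j})$. We have $Z_1^\top=EG$, where $G:\R^d\to(W,N_0)$ maps $(a_i)$ to $\sum_{i<d}a_i\tau^iy$, and $E:(W,N_0)\to\R^\ell$ is the restriction to $[0,\ell)$. By \eqref{eq:growth}, the norm of $G$ is at most $\sqrt d\,\Delta^{d+t}$. Since $N_0(x)^2+|Ex|^2=N_0(\tau^\ell x)^2$ for $x\in W$, we have
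\[
\prod_{i=1}^s\big(1+\sigma_i(E)^2\big)=\Delta^{2\ell}.
\]
It follows that
\[
\vol(Z)\leq(4d)^s\big(\sqrt{2d}\,\Delta^{d+t}\big)^s\Delta^\ell\leq e^{Cs^2t}\Delta^{\ell-d}.
\]
With \eqref{eq:lower} and $\ell-d\geq Rt/4$, we get $M(P)\leq\Delta e^{Cs^2/R}$. This is at most $\Delta e^{1/Q}$ if $C_0$ is large enough. In particular, $|P|_1\leq e^{Cst}$.

\vskip0.2cm
\noindent{\bf Third part.} By \eqref{eq:rec}, the sequence $x=P(\tau)y\in W$ coincides with $P(\tau)\varepsilon$ on $[0,\ell)$, so that $|x_n|\leq|P|_1$ there. Using \eqref{eq:growth} and then \eqref{eq:window}, we obtain
\[
N_0(x)\leq(2u)^{-\lfloor\ell/u\rfloor}N_\ell(x)\leq2\sqrt u\,|P|_1\,e^{-\ell/u}.
\]
As $N_0(y)>\delta$, the smallest singular value of $P(\tau)$ on $(W,N_0)$ is at most $e^{Cst-\ell/u}$. The other ones are at most $|P|_1\Delta^d\leq e^{Cst}$. Since $\ell/u\geq C_0Qs^2t/2$, we conclude that
\[
\prod_{j=1}^s|P(\theta_j)|\leq e^{Cs^2t-C_0Qs^2t/2}\leq e^{-sQn_0},
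\]
provided that $C_0\geq2(C+C_1)$. This gives \eqref{eq:bad}.
\end{proof}

\subsection{Integrability of the Fourier transform}
\label{subsec:count}

We say that $y,y'\in W$ are {\it close at time $n$} if $N_n(y-y')\leq2\delta$, and that an interval $I$ is {\it quiet} for $y$ if $S_I(y)\leq\delta^2/4$. If $I$ is quiet for both $y$ and $y'$, then $S_I(y-y')\leq\delta^2$. The next lemma gives three ways of propagating closeness across an interval. The second one requires no information on what happens inside the interval.

\begin{lemma}\label{lem:cross}
Assume that $W$ is $R$-separating. Let $t=b-a\geq u$, and let $Y\subset W$ be a nonempty set whose elements are pairwise close at time $a$.
\begin{itemize}
\item[(A)] If $[a,b)$ is quiet for all the elements of $Y$, they are pairwise close at time $b$.
\item[(B)] The same conclusion holds if $[b,b+Rt)$ is quiet for all the elements of $Y$.
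\item[(C)] If $t=u$, one can give each $y\in Y$ a label $w(y)\in\Z^{2u}$ with
\[
|w(y)|_1\leq4\Delta^2\big(4\delta^2+S_{[a,a+2u)}(y)\big),
\]
in such a way that two elements with the same label are close at time $b$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $y,y'\in Y$ and $g=y-y'$.

(A) Let $n\in[a,b)$, and assume that $|g_j|=\|g_j\|$ for $j\in[a,n)$. Then $N_n(g)^2\leq5\delta^2$, and \eqref{eq:growth} gives $|g_n|\leq\sqrt5\Delta\delta<1/2$. By induction, $|g_n|=\|g_n\|$ on $[a,b)$. Then \eqref{eq:window} gives $N_b(g)\leq2\delta$.

(B) By \eqref{eq:growth}, $N_b(g)\leq\Delta^t$. Definition \ref{def:sep}, applied to $\tau^bg$, gives $N_b(g)\leq\delta$.

(C) Fix $y^*\in Y$. Given $y\in Y$, we set $x_n=y_n^*$ for $n<a$ and $x_n=[y_n]$ for $n\geq a$. The label consists of the rounded prediction errors
\[
w_n(y)=\big[(\F x)_n\big],\qquad a\leq n<a+2u .
\]
We have $\F x=\F(x-y)$, and $|[r]|\leq4r^2$ for all $r\in\R$. With \eqref{eq:F}, this gives the bound on $|w(y)|_1$.

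Let $x'$ be associated with $y'$ in the same way. If $x$ and $x'$ coincide before $n$, then $w_n(y)-w_n(y')=[y_n]-[y'_n]$, because $f_0=1$. Hence equal labels imply $[y_n]=[y_n']$, and thus $|g_n|\leq1$, on $[a,a+2u)$. By \eqref{eq:window}, $N_{a+2u}(g)\leq2\sqrt u$. By \eqref{eq:growth}, $N_b(g)\leq u^{-1/2}\leq\delta$.
\end{proof}

\begin{theorem}\label{th:count}
If $W$ is $R$-separating, then $\widehat\nu_{A,v}\in L^p(\R^s)$ for all $p\geq C\log(qR)$.
\end{theorem}

\begin{proof}
At the cost of at most doubling $R$, we assume that $R+1=2^r$ for an integer $r\geq1$. For an integer $m\geq1$, we set
\[
W_m=\{y\in W\ :\ S(y)\leq m\delta^2/4\},\qquad J=rm,\qquad L=u2^J .
\]
We shall bound the measure of $W_m$. We first show that its elements are pairwise close at time $-L$. We then associate a small tree with each of them, and we use this tree to propagate closeness up to time $0$.

\vskip0.2cm
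\noindent{\bf First part.} We claim that
\begin{equation}\label{eq:start}
N_{-L}(y)\leq\delta\qquad\text{for all }y\in W_m .
\end{equation}
Otherwise, let $a<-L$ be the last time at which $N_a(y)\leq\delta$, and set $t_i=u(R+1)^i$. By \eqref{eq:growth}, $\delta<N_{a+t_i}(y)\leq\Delta^{t_i}$. Definition \ref{def:sep} then gives $S_{[a+t_i,a+t_{i+1})}(y)>\delta^2$. For $0\leq i<m$, these intervals are disjoint and contained in $(-\infty,0)$. This contradicts $y\in W_m$.

\vskip0.2cm
\noindent{\bf Second part.} Let $y\in W_m$. We mark the index $0$. We then read the indices $-1,-2,\dots$, and we mark an index as soon as the sum of the $\|y_n\|^2$ read since the previous mark exceeds $\delta^2/4$. There are fewer than $m$ negative marks, and every interval of negative indices without a mark is quiet.

For an integer $\omega\in[0,2^J)$, we build a binary tree with root $[-L-\omega u,L-\omega u)$. To a node $[a,b)$ of length $t$, we apply the first of the following rules that is relevant.
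\begin{itemize}
\item If it contains no mark, it is a leaf of type A.
\item If $b\leq0$ and $[b,b+Rt)$ contains no mark, it is a leaf of type B.
\item If $t=u$, it is a leaf of type C.
\item Otherwise, it is cut into two halves.
\end{itemize}
Since $0$ is marked, the interval $[b,b+Rt)$ in the second rule consists of negative indices, and is therefore quiet. The leaf that contains $0$ is $[0,u)$, so the leaves on its left form a partition of $[-L-\omega u,0)$.

Let us bound the average over $\omega$ of the number of nodes that are cut. Exactly $J+1$ of them contain $0$. Any other one is an interval $[a,b)$ with $b\leq0$, of length $t=u2^j$ with $1\leq j\leq J$. Let $n$ be its last mark, and let $n'$ be the next mark on the right. As the second rule does not apply,
\[
n<b\leq n',\qquad n'-n<2^rt .
\]
Set $k=\lceil(n'-n)/u\rceil$, so that $k\leq2^{j+r}$. The interval $(n,n']$ contains at most $k$ multiples of $u$. Each of them belongs to the grid $-\omega u+u2^j\Z$ for a proportion $2^{-j}$ of the values of $\omega$. Moreover, for fixed $\omega$, the pair $(n,j)$ determines the node. Hence the average number of cut nodes whose last mark is a given $n<0$ is at most
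\[
\sum_{j\,:\,2^{j+r}\geq k}\min(1,k2^{-j})\leq r+2 .
\]
The average total number is at most $m(r+2)+J+1\leq5rm$. Therefore, for at least half of the values of $\omega$, at most $10rm$ nodes are cut.

\vskip0.2cm
\noindent{\bf Third part.} By averaging over $y$, we can fix $\omega$ so that at most $10rm$ nodes are cut for all $y$ in a set $W_m'\subset W_m$ of measure at least half that of $W_m$. Listing the nodes in prefix order, with one letter for a cut and one for each type of leaf, we see that at most $4^{20rm+1}$ trees with typed leaves occur on $W_m'$.

Consider the elements of $W_m'$ that share one such tree. By \eqref{eq:start}, they form a single class of sequences that are pairwise close at time $-L-\omega u$. We go through the leaves from left to right, up to time $0$, and we apply Lemma \ref{lem:cross} to each current class. A leaf of type A or B leaves the classes unchanged. A leaf of type C splits each class according to the labels. In the end, the elements of each class are pairwise close at time $0$, and each class is determined by the concatenation of its successive labels.

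There are fewer than $m$ leaves of type C on the left of $0$, since each contains a mark. The corresponding intervals $[a,a+2u)$ cover each negative index at most twice, each index of $[0,u)$ at most once, and no other index. Hence the concatenated label, completed by zeros, is a vector of $\Z^{2um}$ of $\ell^1$ norm at most
\[
4\Delta^2\big(4\delta^2m+2S(y)+u/4\big)\leq m+\Delta^2u .
\]
The number of such vectors is at most
\[
u^{m+\Delta^2u}\Big(\sum_{w\in\Z}u^{-|w|}\Big)^{2um}\leq u^{m+\Delta^2u}e^{6m}.
\]
Each class lies in a ball of radius $2\delta$ of $(W,N_0)$. The measure of $W_m$ is thus at most $V(e^6u2^{40r})^m$, where $V$ does not depend on $m$. We deduce that
\[
\int_We^{-pS(y)}\,{\rm d}y\leq V\sum_{m\geq1}\big(e^6u2^{40r}\big)^me^{-p(m-1)\delta^2/4}.
\]
This series converges for $p\geq C\log(qR)$, and we conclude with \eqref{eq:Fourier}.
\end{proof}

Theorems \ref{th:arith} and \ref{th:count} together give our criterion.

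\begin{corollary}\label{cor:crit}
Let $Q\geq1$ be an integer. If no integer $n_0\geq1$ and nonzero polynomial $P\in\Z[X]$ satisfy \eqref{eq:bad}, then $\widehat\nu_{A,v}\in L^p(\R^s)$ for all $p\geq C\log(qQ)$.
\end{corollary}

\begin{remark}
The argument of Erd\H{o}s and Kahane records the position of every mark. This costs the logarithm of the distance between consecutive marks, which is unbounded. In the proof above, leaves of type B make it unnecessary to locate the marks precisely, and each mark costs only $O(\log(qR))$.
\end{remark}

\section{Applications}
\label{sec:appl}

In this section, we check the assumption of Corollary \ref{cor:crit} in three situations. We say that $(A,v)$ is {\it admissible} if $A\in GL_s(\R)$, $\rho(A)<1$, and $v$ is cyclic for $A^k$ for all $k\geq1$. The last condition holds if $v$ is cyclic for $A$ and no quotient of two distinct eigenvalues is a root of unity, because $A$ is then a polynomial in $A^k$. We set
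\[
h=\log\frac1{|\det A|},\qquad\kappa=\frac{h}{\log(1/\rho(A))}\geq s .
\]
For a similarity, $\kappa=s$. For the measure $\nu_\lambda$, the pair is admissible, $h=\log(1/\lambda)$ and $\kappa=1$. We pass from $L^p$ to $L^1$ with the classical factorization used in \cite{E40}.

\begin{lemma}\label{lem:power}
Let $(A,v)$ be admissible, let $0<\mu\leq1/2$ and assume that $h\leq\mu/2$. Set $k=\lfloor\mu/(2h)\rfloor$, so that $k\geq\mu/(4h)$. For the pair $(A^k,v)$, one has $\Delta\leq e^{\mu/2}$, and \eqref{eq:param} holds with $\Delta_0=2$ and $q=\lceil16\kappa/\mu\rceil$. If $\widehat\nu_{A^k,v}\in L^k$, then $\widehat\nu_{A,v}\in L^1$, and $\nu_{A,v}$ has a continuous density.
\end{lemma}

\begin{proof}
We have $\mu/4\leq kh\leq\mu/2$, hence $1/\log(1/\rho(A^k))=\kappa/(kh)\leq4\kappa/\mu$. Moreover $q\geq\max(s,32)$. This proves the first assertion. The second one follows from H\"older's inequality and
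\[
\widehat\nu_{A,v}(\xi)=\prod_{j=0}^{k-1}\widehat\nu_{A^k,v}\big((A^\top)^j\xi\big).\qedhere
\]
\end{proof}

\subsection{Application to all parameters close to one}

\begin{theorem}\label{th:Lehmer}
There exists an absolute constant $c>0$ with the following property. Assume that \eqref{eq:Lehmer} holds for some $\mu\in(0,1/2]$. Then, in any dimension, $\nu_{A,v}$ has a continuous density for every admissible pair such that
\[
h\leq\frac{c\mu}{\log(\kappa/\mu)} .
\]
In particular, Lehmer's conjecture implies that there exists $\lambda_0<1$ such that $\nu_\lambda$ is absolutely continuous, with a continuous density, for all $\lambda\in(\lambda_0,1)$.
\end{theorem}

\begin{proof}
For small $c$ we have $h\leq\mu/2$. Let $k$ and $q$ be as in Lemma \ref{lem:power}. We apply Corollary \ref{cor:crit} to $(A^k,v)$ with $Q=q$. Assume that $n_0$ and $P$ satisfy \eqref{eq:bad}. Then $\log M(P)\leq\mu/2+1/q<\mu$, so that $M(P)=1$ by \eqref{eq:Lehmer}. All the roots of $P$ thus lie in the closed unit disc. Every eigenvalue $\theta$ of $A^{-k}$ satisfies $|\theta|\geq1+1/q$. Hence $|P(\theta)|\geq q^{-n_0}>e^{-qn_0}$, which contradicts \eqref{eq:bad}.

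Since $\kappa/\mu\geq2$, it follows that $\widehat\nu_{A^k,v}\in L^p$ for all $p\geq C\log(\kappa/\mu)$, where $C$ is absolute. As $k\geq\log(\kappa/\mu)/(4c)$, we can take $p=k$ when $c$ is small enough. Lemma \ref{lem:power} completes the proof.
\end{proof}

\begin{remark}
For similarities and fixed $\mu$, the condition has the form $|\det A|\geq\exp(-c'/\log(2s))$. A lower bound on the determinant is necessary. Indeed, the support of $\nu_{A,v}$ is covered by two translates of its image under $A$, so it is negligible when $|\det A|<1/2$. For comparison, Hare and Sidorov \cite{HS} proved unconditionally that this support has nonempty interior when $|\det A|\geq2^{-1/s}$.
\end{remark}

\subsection{Application to algebraic parameters}

For algebraic eigenvalues, Liouville's inequality replaces \eqref{eq:Lehmer}.

\begin{lemma}\label{lem:Liouville}
Let $\theta$ be algebraic of degree at most $D$. If $P\in\Z[X]$ is nonzero, $\deg P\leq n_0$ and $M(P)<M(\theta)$, then
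\[
|P(\theta)|\geq\big(2^{n_0}M(P)\big)^{-D}M(\theta)^{-n_0}.
\]
\end{lemma}

\begin{proof}
The minimal polynomial of $\theta$ does not divide $P$, since $M(P)<M(\theta)$. Their resultant is therefore a nonzero integer. We bound $|P(\theta')|$ by $|P|_1\max(1,|\theta'|)^{n_0}$ at each of the other conjugates $\theta'$ of $\theta$. This gives $1\leq|P(\theta)|\,|P|_1^{D}M(\theta)^{n_0}$.
\end{proof}

\begin{theorem}\label{th:alg}
There exists an absolute constant $c>0$ with the following property. Let $(A,v)$ be admissible, let $\mu\in(0,1/2]$ and let $D\geq1$ be an integer. Assume that every eigenvalue $z$ of $A$ is algebraic of degree at most $D$, with $\mu\leq\log M(z)\leq D$. If
\[
h\leq\frac{c\mu}{\log(\kappa D/\mu)},
\]
then $\nu_{A,v}$ has a continuous density.
\end{theorem}

\begin{proof}
Let $k$ and $q$ be as in Lemma \ref{lem:power}, and let $\theta=z^{-k}$ be an eigenvalue of $A^{-k}$. The Weil height $\log M/\deg$ of $\theta$ is $k$ times that of $z$, and $(\deg z)/k\leq\deg\theta\leq\deg z$. Hence $\mu\leq\log M(\theta)\leq kD$.

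We apply Corollary \ref{cor:crit} to $(A^k,v)$ with $Q=q(k+2)D$. If $n_0$ and $P$ satisfy \eqref{eq:bad}, then $M(P)<e^\mu\leq\min(2,M(\theta))$. By Lemma \ref{lem:Liouville}, for every eigenvalue $\theta$ of $A^{-k}$,
\[
|P(\theta)|\geq2^{-(n_0+1)D}e^{-kDn_0}\geq e^{-(k+2)Dn_0}>e^{-Qn_0},
\]
which is a contradiction. Therefore $\widehat\nu_{A^k,v}\in L^p$ for all $p\geq C\log(\kappa D/\mu)+C\log(k+2)$, where $C$ is absolute. We have $k\geq\log(\kappa D/\mu)/(4c)\geq(\log2)/(4c)$. For small $c$, each of the two terms is thus at most $k/2$, and Lemma \ref{lem:power} applies.
\end{proof}

\begin{corollary}
There exists an absolute constant $c>0$ such that $\nu_{a/b}$ has a continuous density for all positive integers $a,b$ satisfying \eqref{eq:rational}. In particular, $\nu_{1-1/n}$ has a continuous density for all large $n$.
\end{corollary}

\begin{proof}
For small $c$, the number $\lambda=a/b$ lies in $(1/2,1)$, so that $h\leq2(1-\lambda)$ and $3\leq M(\lambda)\leq b$. We apply Theorem \ref{th:alg} with $\kappa=1$, $\mu=1/2$ and $D=\lceil\log b\rceil$.
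\end{proof}

\subsection{Application to convolution powers}

Our last result does not require $\lambda$ to be close to $1$. It covers $\nu_{2/3}$, as well as singular measures such as the Cantor measure $\nu_{2/5}$. The integers $2,3,\dots$ are counted as Pisot numbers.

\begin{theorem}\label{th:power}
Let $\lambda\in(0,1)$ be algebraic, and assume that $1/\lambda$ is neither a Pisot nor a Salem number. Then $\widehat\nu_\lambda\in L^p(\R)$ for some finite $p$. Consequently, some convolution power of $\nu_\lambda$ has a continuous density.
\end{theorem}

\begin{proof}
Let $\theta=1/\lambda$, and let $D$ be its degree. The equality $M(\theta)=\theta$ would mean that $\theta$ is an algebraic integer whose other conjugates lie in the closed unit disc, which is excluded. Hence $M(\theta)>\theta$, and we can choose an integer $Q$ such that
\[
\theta e^{1/Q}<M(\theta),\qquad Q>(D+1)\log(2M(\theta)).
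\]
By Lemma \ref{lem:Liouville}, the conditions \eqref{eq:bad} cannot hold together. Corollary \ref{cor:crit}, with $\Delta_0=\max(2,\theta)$, gives $\widehat\nu_\lambda\in L^p$ for some integer $p$. The $p$-th convolution power of $\nu_\lambda$ then has an integrable Fourier transform.
\end{proof}

\section{Conclusion and perspectives}

We have shown that the Fourier transform of a Bernoulli convolution can fail to belong to $L^p$, for an explicit range of $p$, only if an integer polynomial of almost minimal Mahler measure is exponentially small at the inverse of the parameter. The proof rests on a consistent and strongly stable recursion, whose spectrum is placed so that its estimates are uniform in the dimension. It reduces absolute continuity on a neighbourhood of $1$ to Lehmer's conjecture, and it gives continuous densities unconditionally for explicit rational and algebraic parameters.

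Removing \eqref{eq:Lehmer} from Theorem \ref{th:Lehmer} would require, in particular, a treatment of Salem numbers close to $1$, should they exist. Their minimal polynomials satisfy \eqref{eq:bad} for every $Q$, so our criterion says nothing about them. Two other questions are whether the dependence on $\kappa$ in Theorem \ref{th:Lehmer} can be removed, and whether the densities obtained here are H\"older continuous.

\end{document}
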